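\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\title[Natural ambient metrics for CR manifolds]
{Natural ambient metrics, Weyl invariants, and GJMS operators for CR manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\renewcommand\a{\alpha}
\renewcommand\b{\beta}
\newcommand\g{\gamma}
\renewcommand\d{\delta}
\newcommand\e{\epsilon}
\renewcommand\th{\theta}
\newcommand\z{\zeta}
\newcommand\pa{\partial}
\newcommand\ol{\overline}
\newcommand\wt{\widetilde}
\newcommand\wh{\widehat}
\newcommand\br{\boldsymbol{r}}
\newcommand\bC{\mathbb{C}}
\newcommand\bN{\mathbb{N}}
\newcommand\cE{\mathcal{E}}
\newcommand\cH{\mathcal{H}}
\newcommand\cN{\mathcal{N}}
\newcommand\cO{\mathcal{O}}
\newcommand\sA{\mathsf{A}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Cas}{Cas}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
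\DeclareMathOperator{\im}{Im}

\newtheorem{lem}{Lemma}[section]
\newtheorem{theorem}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[lem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
Marugame constructed an ambient metric for CR $3$-manifolds that is determined to infinite order, derived from it the CR GJMS operators of all orders, and asked whether its Weyl invariants exhaust the local CR invariants. We answer this question affirmatively for scalar invariants of every weight. We also prove that no such metric exists in any other dimension: in dimension $2n+1\ge5$, a natural ambient metric cannot be continued beyond order $n$, whatever equations are imposed on it. Nevertheless, the CR GJMS operators exist for all admissible weights in every dimension. This supplies all the operators missing from the existence theorems of Gover and Graham.
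\end{abstract}
\maketitle

\section{Introduction}

A strictly pseudoconvex CR manifold $M$ of dimension $2n+1$ determines Fefferman's conformal structure on a circle bundle over $M$, and hence a Fefferman-Graham ambient metric \cite{F1,FG}. This metric is a power series in a transverse variable $\rho$. The Ricci-flat equation fixes its coefficients through order $n$, but at order $n+1$ the equation is obstructed and a free term appears. The free term limits the two main applications of the metric, namely the description of local invariants \cite{F2,BEG} and the construction of invariant powers of the sublaplacian $\Delta_b$ \cite{GJMS,GG}. Hirachi \cite{H1} and Graham-Hirachi \cite{GrH} continued the expansion by keeping the free term as an additional parameter.

In dimension $3$, Marugame removed the parameter, starting from the self-dual Einstein ACH metric of \cite{M1}. We call a rule a {\it natural ambient metric of order $m$} if it prescribes the coefficients through order $m$ by universal formulas in the Tanaka-Webster curvature and torsion, in such a way that a change of contact form changes the metric only by a diffeomorphism; see Definition \ref{natural}. Let $E$ and $K$ denote the generators of the dilations and of the circle action on the ambient space. (Our $K$ is twice the field $\wt K$ of \cite{M2}.) We use the following part of his result.

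\begin{theorem}[{\cite[Theorem 1.3]{M2}}]\label{marugame}
Strictly pseudoconvex CR $3$-manifolds admit a natural ambient metric $\wt g$ of infinite order which satisfies $\wt\nabla E=\mathrm{id}$, $\wt g(K,K)=\wt g(E,E)=:\wt\rho$, and
\begin{equation}\label{EM}
\wt\rho^{\,2}\Ric+2\wt\rho N-(\tr N)K\otimes K=O(\rho^\infty),\qquad
N_{ab}:=\wt\nabla_aK^c\,\wt\nabla_bK_c-\wt g_{ab}.
\end{equation}
\end{theorem}

In this paper we decide how far this theorem and its two applications extend. The first result gives the optimal order in every dimension.

\begin{theorem}\label{order}
Strictly pseudoconvex CR manifolds of dimension $2n+1$ admit a natural ambient metric of order $m$ if and only if $n=1$ or $m\le n$.
\end{theorem}

The new assertion is the nonexistence for $n\ge2$ and $m=n+1$. No field equation, K\"ahler condition, or straightness is assumed, so no substitute for self-duality can work in higher dimensions.

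The second result shows that, in the one dimension where it exists, the infinite order metric captures every scalar invariant. A {\it Weyl invariant} of the metric in Theorem \ref{marugame} is a linear combination of complete contractions of tensor products of $K$, $\wt\nabla K$ and the covariant derivatives $\wt\nabla^l\wt R$ of the curvature, homogeneous of a fixed degree and restricted to $\rho=0$. Each of these is a scalar CR invariant, and the converse is posed as a question in \cite[\S1]{M2}.

\begin{theorem}\label{complete}
Every scalar CR invariant of strictly pseudoconvex CR $3$-manifolds, of any weight $(-s,-s)$, is a Weyl invariant of the metric in Theorem \ref{marugame}.
\end{theorem}

The closest earlier result is due to Hirachi \cite[Theorems 2 and 3]{H1}. He proved, in all dimensions, that the CR invariants are those Weyl invariants of a K\"ahler ambient metric which do not depend on the free parameter. In dimension $3$ this independence is automatic exactly for $s\le5$, and for larger $s$ the problem of selecting the independent ones remains. Theorem \ref{complete} gives a spanning set with no selection. We do not treat the analogous problem for $n\ge2$.

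The other application in \cite{M2} is the existence of the CR GJMS operators of all orders in dimension $3$. Theorem \ref{order} rules out that method for $n\ge2$. Moreover, in even-dimensional conformal geometry the operators beyond the critical order do not exist \cite{GoH}. Our third result is that the CR operators always exist.

\begin{theorem}\label{GJMS}
Let $n\ge1$, and let $(w,w')\in\bC^2$ be such that $w-w'\in\mathbb{Z}$ and $k:=n+1+w+w'$ is a positive integer. On Levi-nondegenerate CR manifolds of dimension $2n+1$, there is a CR invariant natural differential operator
\[
P_{w,w'}\colon\cE(w,w')\longrightarrow\cE(w-k,w'-k)
\]
with the same principal part as $\Delta_b^k$.
\end{theorem}

Gover-Graham \cite[Theorems 1.1--1.3]{GG} proved this when $k\le n+1$, when $(w,w')\notin\bN_0\times\bN_0$, and when $n=1$. The weight $(1,1)$ was treated by Gover and Hirachi in the appendix to \cite{HMM}. As far as we know, the remaining weights in $\bN_0\times\bN_0$ were open for every $n\ge2$.

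To prove Theorem \ref{order}, we compare a natural ambient metric with Fefferman's K\"ahler metric to first order at the sphere, in the linearized setting described in \cite{H2}. A Casimir argument shows that the difference contains a nonzero invariant operator $\cE(1,1)\to\cE_{\a\b}(-n,-n)$, and such an operator exists only for $n=1$. In that case it determines the jets of the CR structure and yields an ambient tensor to which the method of Bailey-Eastwood-Graham \cite{BEG} applies. This leads to Theorem \ref{complete}. For Theorem \ref{GJMS}, we observe that the critical power of the K\"ahler Laplacian is independent of the free term even when it acts on tensors. The curved translation principle of Eastwood-Rice \cite{ER}, in the tractor form used in \cite{GG}, then moves it to the missing weights.

\medskip

Section 2 collects the background on ambient metrics. Theorem \ref{order} is proved in \S3 and Theorem \ref{complete} in \S4. The proof of Theorem \ref{GJMS}, which depends only on \S2, is given in \S5.

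\medskip

{\it Notation}: We put $\bN_0=\{0,1,2,\dots\}$. Greek indices refer to $T^{1,0}M$, the indices $A,B,\dots$ to holomorphic ambient directions, and $a,b,\dots$ to real ambient directions. Brackets denote skew symmetrization. CR structures are integrable, all constructions are local, and ambient tensors are treated as Taylor series along $\rho=0$.

\section{CR manifolds and ambient metrics}

\subsection{Natural objects}
We follow the conventions of \cite[\S2]{GG}. A contact form $\th$ has a Reeb field $T$, admissible frames $(T,Z_\a,Z_{\ol\a})$ with dual coframes $(\th,\th^\a,\th^{\ol\a})$, and a Tanaka-Webster connection $\nabla^{\rm TW}$ with torsion $A_{\a\b}$. Fix an $(n+2)$-nd root $\cE(-1,0)$ of the canonical bundle $K_M$, and let $\cN$ be the complement of its zero section, with $\bC^*$-action $\d_\lambda$. A density $f\in\cE(w,w')$ is a function on $\cN$ with $\d_\lambda^*f=\lambda^w\bar\lambda^{w'}f$. For $\wh\th=e^\Upsilon\th$ and symmetric $\tau\in\cE_{\a\b}(w,w)$, the transformation laws in \cite[\S2]{GG} give
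\begin{equation}\label{curl}
\wh\nabla^{\rm TW}_{[\g}\tau_{\a]\b}=\nabla^{\rm TW}_{[\g}\tau_{\a]\b}+(w-1)\Upsilon_{[\g}\tau_{\a]\b}.
\end{equation}

A tensor or operator attached to $(M,\th)$ is {\it natural} if it is given by a universal polynomial formula in the Levi form, its inverse, $\nabla^{\rm TW}$, and the curvature and torsion. A {\it scalar CR invariant of weight $(-s,-s)$} is a natural function with $I_{\wh\th}=e^{-s\Upsilon}I_\th$. By formal embeddability, every finite jet of a CR structure is realized by a real analytic hypersurface in $\bC^{n+1}$. Identities between natural objects may therefore be checked on real analytic data.

\subsection{Natural ambient metrics}
The space $\cN$ is an $(n+2)$-fold cover of the metric bundle of the Fefferman conformal structure \cite[\S5]{GG}. It carries the tautological tensor $\boldsymbol{g}=t^2g^{\rm F}_\th$, where $g^{\rm F}_\th$ is the Fefferman metric and $t$ is the fiber coordinate determined by $\th$. With Lee's connection form $\sigma$ \cite{L}, we have the coframe
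\begin{equation}\label{coframe}
dt/t,\quad\sigma,\quad\th^\a,\quad\th^{\ol\a},\quad\th.
\end{equation}
A {\it pre-ambient metric} is a metric $\wt g$ near $\cN=\cN\times\{0\}$ in $\cN\times\mathbb{R}_\rho$ which pulls back to $\boldsymbol g$ and satisfies $\d_\lambda^*\wt g=|\lambda|^2\wt g$. The vector fields $E$ and $K$ generate $\d_{e^x}$ and $\d_{e^{ix}}$, $x\in\mathbb R$.

Given $\th$, let $V$ be the null vector field along $\cN$ with $\wt g(V,\cdot)|_{T\cN}=t\,dt$. The map $(y,\rho)\mapsto\exp_y(\rho V)$ is the unique equivariant diffeomorphism fixing $\cN$ that brings $\wt g$ to the {\it normal form}
\begin{equation}\label{normal}
2t\,dt\cdot d\rho+\boldsymbol g+\sum_{j\ge1}(t^2\rho)^jg^{(j)}_\th;
\end{equation}
see \cite[Chapters 2 and 3]{FG}. The coefficients $g^{(j)}_\th$ are symmetric $2$-tensors on $\cN$ with $\d_\lambda^*g^{(j)}_\th=|\lambda|^{2-2j}g^{(j)}_\th$.

\begin{dfn}\label{natural}
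A {\it natural ambient metric of order $m\le\infty$} assigns to each $(M,\th)$ tensors $g^{(j)}_\th$, $1\le j\le m$, of this homogeneity such that:
\begin{itemize}
\item[(i)] The components of $t^{2j-2}g^{(j)}_\th$ in the coframe \eqref{coframe} are natural tensors.
\item[(ii)] The metrics \eqref{normal} for any two contact forms agree modulo $O(\rho^{m+1})$ after an equivariant diffeomorphism fixing $\cN$ pointwise.
\end{itemize}
\end{dfn}

\begin{lem}\label{compare}
Let $\wt g,\wt g'$ be pre-ambient metrics, and let $\varrho$ be a homogeneous defining function of $\cN$ with $d\varrho=\wt g(E,\cdot)$ along $\cN$. Suppose that $\wt g'-\wt g=\varrho^jb$ with $j\ge1$. Then, for each $\th$, their normal form coefficients agree below order $j$ and differ by $b|_{T\cN}$ at order $j$.
\end{lem}
\begin{proof}
The two metrics have the same $V$, and their Christoffel symbols differ by $O(\varrho^{j-1})$. Hence, in local coordinates, the maps $\exp_y(\rho V)$ differ by $O(\rho^{j+1})$, as do their derivatives in $y$. Since $\varrho(\exp_y(\rho V))=t^2\rho+O(\rho^2)$, the claim follows.
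\end{proof}

Applying the lemma to a metric \eqref{normal} and its truncation, we see that a change of contact form acts on the coefficients by
\begin{equation}\label{triangular}
g^{(j)}_{\wh\th}=g^{(j)}_\th+\Psi_j\bigl(g^{(1)}_\th,\dots,g^{(j-1)}_\th\bigr),
\end{equation}
where $\Psi_j$ is a differential polynomial whose coefficients depend on $M,\th,\wh\th$.

\subsection{K\"ahler ambient metrics}\label{kahler}
For a hypersurface $M\subset\bC^{n+1}$, we identify $\cN$ with the cone over $M$ in $\bC^{n+2}$, using homogeneous coordinates $(\z^A)=\z^0(1,z^1,\dots,z^{n+1})$. A {\it Fefferman potential} is a real defining function $\br$ of $\cN$ of weight $(1,1)$, with sign fixed by the orientation of $\th$, such that
\[
|\det(\pa_A\pa_{\ol B}\br)|=1+O(\br^{n+2}).
\]
By \cite{F1}, it exists, is given by an explicit recursion, and is unique modulo $O(\br^{n+3})$. Biholomorphisms lift to volume preserving homogeneous maps, and so preserve the class of potentials. The K\"ahler metric $g[\br]$ with components $g_{A\ol B}=\pa_A\pa_{\ol B}\br$ is a pre-ambient metric \cite{F1,L}, \cite[\S5]{GG}. For this metric, $K=JE$ and $g[\br](E,E)=2\br$.

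Let $\nabla$ be its connection, and put $\nabla^A=g^{A\ol B}\nabla_{\ol B}$ and $\z_A=\pa_A\br$. Homogeneity gives
\[
g^{A\ol B}\z_A=\ol{\z^B},\qquad \z^A\z_A=\br,\qquad
\nabla_B\z^A=\nabla^A\z_B=\d_B^A,\qquad \nabla^B\z^A=\nabla_B\z_A=0.
\]
We consider tensors $U$ with unbarred upper and lower indices. Such a tensor has {\it weight} $(w,w')$ and {\it degree} $w+w'$ if its components in the coordinates $\z$ have weight $(w,w')$; equivalently, $\z^A\nabla_AU=wU$ and $\z_A\nabla^AU=w'U$. Thus $\z^A$ has weight $(1,0)$ and $\z_A$ has weight $(0,1)$. Put
\begin{equation}\label{laplacian}
\Delta U:=g^{A\ol B}\nabla_A\nabla_{\ol B}U=g^{A\ol B}(\pa_A+\Gamma_A)\pa_{\ol B}U,
\end{equation}
where $\Gamma_A$ is the action of $\Gamma_{AB}^C=g^{C\ol D}\pa_Ag_{B\ol D}$ on the indices of $U$. For $U$ of degree $\nu$, the Leibniz rule gives
\begin{align}
\Delta(\br^mU)&=\br^m\Delta U+m(n+1+m+\nu)\br^{m-1}U,\label{comm1}\\
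\Delta^{j+1}(\br U)&=\br\Delta^{j+1}U+(j+1)(n+2+\nu-j)\Delta^jU.\label{comm2}
\end{align}
The next two lemmas are the ambient forms of the GJMS construction \cite{GJMS} and of the tractor $D$ operators \cite{GG}.

\begin{lem}\label{extension}
Let $U$ have degree $\nu$, with $k=n+1+\nu$ a positive integer. Then $\Delta^kU|_\cN$ depends only on $U|_\cN$. The tensor $U|_\cN$ has an extension, unique modulo $O(\br^k)$, with $\Delta U=\br^{k-1}\Theta$ for some $\Theta$. For this extension, $\Delta^kU=(-1)^{k-1}((k-1)!)^2\,\Theta$ on $\cN$.
\end{lem}
\begin{proof}
The first claim is \eqref{comm2} with $j=k-1$, applied to a tensor of degree $\nu-2$. By \eqref{comm1}, adding $\br^mU'$ to $U$ changes $\Delta U$ by $m(k-m)\br^{m-1}U'+O(\br^m)$, which gives the extension inductively. The last claim follows by applying \eqref{comm1} repeatedly.
\end{proof}

On tensors of degree $\nu$, define
\[
D_A:=(n+\nu)\nabla_A-\z_A\Delta,\qquad D^A:=(n+\nu)\nabla^A-\z^A\Delta.
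\]
They lower the weight by $(1,0)$ and $(0,1)$ respectively.

\begin{lem}\label{D}
The operators $D_A,D^A$ restrict to operators on tensors along $\cN$, and these restrictions do not depend on $\br$. If $\Phi$ has weight $(v,v')$, then on $\cN$
\begin{equation}\label{divide}
\begin{aligned}
D^A(\z_A\Phi)&=(n+v+v'+2)(n+v'+1)\Phi,\\
D_A(\z^A\Phi)&=(n+v+v'+2)(n+v+1)\Phi.
\end{aligned}
\end{equation}
\end{lem}
\begin{proof}
By \eqref{comm1}, both operators map multiples of $\br$ to multiples of $\br$. By \eqref{laplacian}, they involve at most three derivatives of $\br$, and these are unambiguous on $\cN$. We have $\nabla^A(\z_A\Phi)=(n+2+v')\Phi$ and $\Delta(\z_A\Phi)=\z_A\Delta\Phi+\nabla_A\Phi$. Hence $D^A(\z_A\Phi)=\{(n+v+v'+1)(n+2+v')-v\}\Phi$ on $\cN$, which is the first formula. The second is computed in the same way.
\end{proof}

\subsection{The flat model}
Write $\infty$ for the index $n+1$. The flat potential is
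\[
\br_0=\z^0\ol{\z^\infty}+\z^\infty\ol{\z^0}+\textstyle\sum_\a|\z^\a|^2,
\]
with symmetry group $G=U(n+1,1)$. Let $(e_A)$ be the standard basis and take $e=e_0$ as base point, so that $\z_\infty=1$ and the other $\z_A$ vanish at $e$. We use the elements $a_\lambda=\mathrm{diag}(\lambda,1,\dots,1,\lambda^{-1})$, $\lambda>0$, and the unipotent radical $G_+$ of the stabilizer of $\bC e$. The group $G_+$ fixes $e$ and is transitive on the null vectors $v$ with $v^\infty=1$.

In the coordinates $z^\a=\z^\a/\z^0$ and $\xi=-2i\z^\infty/\z^0$, the hypersurface is the Heisenberg group $\im\xi=|z|^2$. With $u=\re\xi$, the frame $Z_\a=\pa/\pa z^\a+i\ol{z^\a}\pa_u$ is parallel for the standard contact form, and $T$ is a constant multiple of $\pa_u$. In the flat model of any signature, $\Delta^k$ induces an operator on densities whose principal part is a nonzero multiple of that of $\Delta_b^k$, for every $k=n+1+w+w'\ge1$; see \cite[\S\S1, 5]{GG}.

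\section{The obstruction to natural ambient metrics}

In this section and the next, $\br=\br_0$, and $\cN$ and $\Delta$ refer to the flat model.

\subsection{Deformations of the model}
A {\it deformation} is a smooth family $\br_\e$ of Fefferman potentials, for hypersurfaces $M_\e$, that starts at $\br$. Its derivative $\psi=\pa_\e\br_\e|_{\e=0}$ lies in the space $\cH$ of real functions of weight $(1,1)$ with
\[
\Delta\psi=\br^{n+2}\cO\quad\text{for some }\cO.
\]
We put $f=\psi|_\cN$. Then $M_\e$ is given by $\im\xi=|z|^2+\e f+O(\e^2)$.

By Lemma \ref{extension}, each real $f\in\cE(1,1)$ extends to an element of $\cH$ by a differential operator, and the extension is unique up to a term $\br^{n+3}a$. Every $\psi\in\cH$ comes from a deformation: take potentials $\br_\e$ for the hypersurfaces $\{\br+\e\psi=0\}$, and add $\e\br_\e^{n+3}a$ with a suitable $a$. The density $\cO|_\cN$ is a nonzero multiple of $\Delta^{n+3}\psi|_\cN$, so it does not vanish for all $\psi$.

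The complexified Lie algebra of $G$ acts by the vector fields $L^A_B=\z^A\pa_B-\z_B\pa^A$. On functions of weight $(w,w)$, the Casimir operator $\Cas=L^A_BL^B_A$ equals $2w(w+n+1)-2\br\Delta$. In particular,
\begin{equation}\label{cas}
\bigl(\Cas-2(n+2)\bigr)\psi=-2\br^{n+3}\cO\qquad(\psi\in\cH).
\end{equation}

\subsection{Invariant operators on $\cE(1,1)$}
\begin{lem}\label{operators}
Let $w\le0$ be an integer. Consider a nonzero $G$-invariant differential operator from $\cE(1,1)$ to one of the bundles
\[
\cE(w,w),\qquad\cE_\a(w,w),\qquad\cE_{(\a\b)}(w,w),\qquad\cE^\circ_{\a\ol\b}(w,w),
\]
where $\circ$ denotes the trace-free part. Then either the target is $\cE(-n-2,-n-2)$, or $n=1$ and the target is $\cE_{11}(-1,-1)$.
\end{lem}
\begin{proof}
On sections of an irreducible homogeneous bundle, $\Cas$ acts by the scalar $\sum_{i=0}^{n+1}\lambda_i(\lambda_i+n+1-2i)$, where $\lambda$ is the highest weight of the dual of the inducing representation; see, e.g., \cite{CS}. For the four bundles, $\lambda$ is obtained from $(w,0,\dots,0,-w)$ by adding $(-1,1,0,\dots,0)$ for each unbarred index and $(0,\dots,0,-1,1)$ for each barred index. The scalars are, in order,
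\[
2w(w+n+1),\quad 2w(w+n),\quad 2w(w+n-1)+4,\quad 2w(w+n-1).
\]
An invariant operator commutes with $\Cas$, which equals $2(n+2)$ on $\cE(1,1)$. For integers $w\le0$, this leaves only $\cE(-n-2,-n-2)$ and $\cE_{(\a\b)}(-n,-n)$.

Let $Q$ be an invariant operator into the latter bundle. On the Heisenberg group it is left invariant and $U(n)$-equivariant. Write it in terms of monomials with all $Z_\g$ on the left. Weyl's theorem for $U(n)$ then shows that $Q_{\a\b}=Z_\a Z_\b Q'$ for a scalar operator $Q'$. The $Z_\g$ commute, so $\tau=Q(f)$ satisfies $\nabla^{\rm TW}_{[\g}\tau_{\a]\b}=0$ for every $f$. By invariance, the same equation holds for the pull-back $e^\Upsilon\th$ of the contact form by any element of $G_+$. Thus \eqref{curl} gives $\Upsilon_{[\g}\tau_{\a]\b}=0$. At the origin, $\Upsilon_\g$ takes all values as the element of $G_+$ varies. If $n\ge2$, this forces $\tau=0$ at the origin for every $f$, and hence $Q=0$.
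\end{proof}

\subsection{Comparison with the K\"ahler metric}
Suppose that a natural ambient metric of order $m\ge n+1$ is given. For a hypersurface with a Fefferman potential and a contact form, let $B^{(j)}$ be the $j$-th coefficient of the natural metric minus the $j$-th normal form coefficient of the K\"ahler metric.

\begin{prop}\label{difference}
{\rm(i)} For the flat potential, $B^{(j)}=0$ for all $j\le m$.

{\rm(ii)} Along any deformation, $B^{(j)}=O(\e^2)$ for $j\le n$, and $B^{(n+1)}=\e\,b(\psi)+O(\e^2)$ with
\begin{equation}\label{b-form}
b(\psi)=Q_{\a\b}\,\th^\a\cdot\th^\b+\ol{Q_{\a\b}}\,\th^{\ol\a}\cdot\th^{\ol\b}+\th\cdot\eta.
\end{equation}
Here $\eta$ is a combination of $\th^\a,\th^{\ol\a},\th$, and $f\mapsto Q_{\a\b}$ is a nonzero $G$-invariant differential operator $\cE(1,1)\to\cE_{(\a\b)}(-n,-n)$.
\end{prop}
\begin{proof}
(i) Assume that the lower $B^{(i)}$ vanish. By \eqref{triangular}, $B=B^{(j)}$ is independent of $\th$, and hence $G$-invariant. The map $\d_\lambda^{-1}a_\lambda$ fixes $e$ and pulls $B$ back to $\lambda^{2j-2}B$. It acts on the summands of $T_e\cN=\bC e_0\oplus\bC^n\oplus i\mathbb{R}e_\infty$ by $1,\lambda^{-1},\lambda^{-2}$. Thus only the components of $B$ on $\bC e_0\times\bC e_0$ can be nonzero. For each $c\in\bC$, some element of $G_+$ sends $e_1$ to $e_1+ce_0$. For $v\in\bC e_0$ we get $B(v,ce_0)=B(v,e_1+ce_0)=B(v,e_1)=0$. So $B=0$.

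(ii) Choose contact forms $\th_\e$ on $M_\e$, and let $b^{(j)}$ be the derivative of $B^{(j)}$ at $\e=0$. By (i), this is a tensor on $\cN$ which does not depend on how the cones over the $M_\e$ are identified. Suppose that $b^{(i)}=0$ for all $i<j$. Then \eqref{triangular} shows that $b^{(j)}$ does not depend on $\th_\e$. If we take $\th_\e$ to be induced by $\br_\e/|\z^0|^2$, the components of $B^{(j)}$ are smooth functions of finite jets of $\br_\e$. Therefore $b^{(j)}$ is a linear differential operator in $\psi$. It is $G$-equivariant, since it involves no choices.

Consider the deformation $\br+\e\br^{n+3}a$. The hypersurface stays fixed, and $g_{A\ol B}$ changes by $\e(n+3)(n+2)\br^{n+1}a\,\z_A\z_{\ol B}+O(\br^{n+2})$. On $T\cN$, the form $\pa\br=-\ol\pa\br$ is a nonzero constant multiple of $t^2\th$. Lemma \ref{compare} gives
\begin{equation}\label{ambiguity}
b^{(j)}(\br^{n+3}a)=0\quad(j\le n),\qquad b^{(n+1)}(\br^{n+3}a)=c\,a\,t^4\th^2,\quad c\ne0.
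\end{equation}
Thus $b^{(j)}$ for $j\le n$, and $b^{(n+1)}$ modulo $\th^2$, are differential operators in $f$.

Give level $0$ to $dt/t$ and $\sigma$, level $1$ to $\th^\a$ and $\th^{\ol\a}$, and level $2$ to $\th$. This defines an invariant filtration of the symmetric $2$-tensors. Up to conjugation, the components of $b^{(j)}$ at each level lie in sums of the following bundles:
\[
\begin{array}{c|l}
0&\cE(1-j,1-j)\\
1&\cE_\a(1-j,1-j)\\
2&\cE_{(\a\b)}(1-j,1-j),\quad\cE^\circ_{\a\ol\b}(1-j,1-j),\quad\cE(-j,-j)\\
3&\cE_\a(-j,-j)\\
4&\cE(-j-1,-j-1)
\end{array}
\]
The components at the lowest nonvanishing level are invariant operators. By Lemma \ref{operators} and induction on $j$, we obtain $b^{(j)}=0$ for $j\le n$. The same lemma shows that $b=b^{(n+1)}$ has the form \eqref{b-form}, with $Q$ invariant.

Suppose that $Q=0$. Then the components of level $3$ vanish as well, so $b$ takes values in the line bundle $\cE(-n-2,-n-2)$ spanned by $\th^2$. On this bundle $\Cas=2(n+2)$. Equivariance and \eqref{cas} give
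\[
0=\bigl(\Cas-2(n+2)\bigr)b(\psi)=-2\,b(\br^{n+3}\cO).
\]
By \eqref{ambiguity}, this means that $\cO|_\cN=0$ for every $\psi\in\cH$, which is false.
\end{proof}

\begin{proof}[Proof of Theorem \ref{order}]
If $n\ge2$ and $m\ge n+1$, Proposition \ref{difference} produces an operator that Lemma \ref{operators} excludes. For $m\le n$, we take the Fefferman-Graham metric. Its coefficients through order $n$ are universal expressions in the Fefferman metric and satisfy Definition \ref{natural}(ii) \cite[Chapters 2 and 3]{FG}. They are natural by the formulas of \cite{L} for the Levi-Civita connection of $g^{\rm F}_\th$. The case $n=1$ is Theorem \ref{marugame}.
\end{proof}

\section{Weyl invariants in dimension three}

Now let $n=1$, and let $\wt g$ be the metric of Theorem \ref{marugame}. Let $Q=Q_{11}$ be the operator attached to it by Proposition \ref{difference}.

\subsection{The leading part of an invariant}
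By \cite{CM}, a real analytic strictly pseudoconvex hypersurface in $\bC^2$ can be brought, at any point, to the normal form
\[
\im\xi=|z|^2+f_\sA,\qquad f_\sA=\sum\sA^l_{pq}\,z^p\bar z^qu^l,
\]
where the sum runs over $l\ge0$ and $p,q\ge2$ with $\max(p,q)\ge4$. We call $f$ {\it trivial} if $f=\re(h_0+\bar zh_1)$, where $h_0,h_1$ are holomorphic functions of $(z,\xi)$ restricted to the model. These are the first variations of the images of the model under holomorphic coordinate changes.

\begin{lem}\label{jets}
The operator $Q$ annihilates trivial functions. Each $\sA^l_{pq}$ is a linear combination of derivatives of $Q(f_\sA)$ and $\ol{Q(f_\sA)}$ at the origin.
\end{lem}
\begin{proof}
The first claim follows from Proposition \ref{difference}(i), applied to the transported flat potentials. Replacing $h_j$ by $ih_j$, we see that the complex linear extension of $Q$ annihilates $h_0+\bar zh_1$. Invariance under translations, rotations and dilations gives
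\[
Q=c_0Z_1^4Z_{\ol1}^2+c_1Z_1^3Z_{\ol1}\pa_u+c_2Z_1^2\pa_u^2.
\]
Applying $Q$ to $z^2\xi^2$ and to $\bar zz^3\xi$ shows that $c_2=c_1=0$. Thus $c_0\ne0$.

Let $f_\sA$ be a nonzero weighted homogeneous polynomial, where $z$ has weight $1$ and $u$ has weight $2$. Let $F(z,\bar z)u^l$ be its term of highest degree in $u$. The coefficient of $u^l$ in $Q(f_\sA)$ is $c_0\pa_z^4\pa_{\bar z}^2F$. This is nonzero, because $F$ is real and so contains a monomial with $p\ge4$ and $q\ge2$. Hence $Q$ is injective on the normal forms of each weight, which proves the second claim.
\end{proof}

Let $I\ne0$ be a scalar CR invariant of weight $(-s,-s)$, $s>0$. Its value at the origin of a normal form is a nonzero polynomial $I(\sA)$. This polynomial is homogeneous of weight $2s$ if $\sA^l_{pq}$ is given the weight $p+q+2l-2\ge4$. Let $I_d(\sA)$ be its part of lowest degree $d$. Then $1\le d\le s/2$.

Given a deformation, normalize $M_\e$ by coordinate changes which depend smoothly on $\e$ and start at the identity. The normal form coefficients are then $\e\sA+O(\e^2)$, where $f-f_\sA$ is trivial as a formal series. This can be done at any point of the model, so
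\[
I(M_\e)=\e^dI_d(f)+O(\e^{d+1})
\]
for a $G$-equivariant operator $f\mapsto I_d(f)\in\cE(-s,-s)$ with $I_d(f)(e)=I_d(\sA)$. Lemma \ref{jets} now gives:
\begin{equation}\label{leading}
\text{$I_d(f)(e)$ is a form of degree $d$ in the jets of $Q(f)$ and $\ol{Q(f)}$ at $e$.}
\end{equation}

\subsection{The linearized curvature}
Choose contact forms $\th_\e$, and use the normal form map of $g[\br_\e]$ to transfer the metric $\wt g$ of $M_\e$ to $\bC^3$. By Proposition \ref{difference}, the resulting metrics satisfy
\begin{equation}\label{gamma}
\wt g_\e=g[\br_\e]+\e\g+O(\e^2),\qquad\g=\br^2b.
\end{equation}
Along $\cN$, the tensor $b$ is given by \eqref{b-form}. In particular, it is trace-free and is annihilated by $E$ and $K$ there.

The metric $\wt g_0$ is the flat metric $g$, for which $\nabla K=J$. So the curvature, the tensor $N$ in \eqref{EM}, and $S_{abc}:=\wt\nabla_a\wt\nabla_bK_c$ all vanish at $\e=0$. We denote their derivatives at $\e=0$ by $R$, $N$ and $S$, and similarly for $\Ric$ and $\Scal$. Another choice of $\th_\e$ changes $\wt g_\e$ by diffeomorphisms starting at the identity, which does not affect these derivatives. Hence they are $G$-equivariant linear operators in $\psi$.

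Since $K$ is a Killing field, $S_{abc}=\pm K^dR_{dabc}$. Since $\wt\nabla E=\mathrm{id}$, every contraction of $E$ with $R$ vanishes. Taking the Hessian of $\wt g(K,K)=\wt g(E,E)$ gives
\begin{equation}\label{KS}
K^cS_{abc}=-N_{ab}.
\end{equation}
Before linearization, $N=-(\wt\nabla K)^2-1$ commutes with the endomorphism $\wt\nabla K$. Therefore the linearized $N$ commutes with $J$; that is, $N$ is Hermitian.

\begin{lem}\label{Y}
The $(3,0)$-part of $S$ has the form $S_{ABC}=\br Y_{ABC}$, where $Y$ has weight $(-3,0)$. The tensor $Y$ is skew in its last two indices, and its contraction with $\z^A$ in any index vanishes identically. In the Heisenberg frame along $\cN$, its component $Y_{1\infty1}$ is a nonzero constant multiple of $Q(f)$.
\end{lem}
\begin{proof}
The tensor $S$ vanishes for the K\"ahler metrics $g[\br_\e]$, so only $\g$ contributes to it. Put $\kappa_c=K^d\g_{dc}$. The variation of $\nabla_bK_c$ is $\pa_{[b}\kappa_{c]}$. With $\dot\Gamma_{ab,c}=\frac12(\pa_a\g_{bc}+\pa_b\g_{ac}-\pa_c\g_{ab})$, we obtain
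\[
S_{ABC}=\pa_A\pa_{[B}\kappa_{C]}+i\dot\Gamma_{AB,C}-i\dot\Gamma_{AC,B}
=\pa_A\pa_{[B}\kappa_{C]}+2i\,\pa_{[B}\g_{C]A}.
\]
Since $\g=\br^2b$ and $\kappa=\br^3\kappa'$ for some $\kappa'$, this is divisible by $\br$, and on $\cN$
\[
Y_{ABC}=6\,\z_A\z_{[B}\kappa'_{C]}+4i\,\z_{[B}b_{C]A}.
\]
At $e$ this gives $Y_{1\infty1}=2ib_{11}$. Translating the frame by the Heisenberg group gives the same formula at the other points.

As $\d_\lambda^*S=|\lambda|^2S$, the components $S_{ABC}$ have weight $(-2,1)$. Finally, $\z^A\pa_A=\frac12(E-iK)$. The field $E$ annihilates $S$ in every index, and $K$ annihilates it in the first. In the other two indices we use \eqref{KS} and $N_{AB}=0$.
\end{proof}

\subsection{Admissible tensors}
We call a homogeneous tensor along $\cN$, depending on $\psi$, {\it admissible} if it is the restriction of a linear combination of partial contractions of tensor products of $g$, $g^{-1}$, $J$, $E$ and the derivatives $\pa^lR$. Projections to complex types preserve admissibility. So do $D_A$ and $D^A$, because they may be applied to any ambient formula for the tensor. Here barred indices are raised or lowered with $g$. An ambient tensor is {\it strongly admissible} if all its derivatives, including the tensor itself, are admissible along $\cN$. For example, $\br Y$ is strongly admissible. The next two lemmas allow us to remove the factor $\br$ in products.

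\begin{lem}\label{division}
If $U$ has degree $\nu\le-4$ and $\br U$ is strongly admissible, then so is $U$.
\end{lem}
\begin{proof}
By \eqref{comm2}, $\Delta^{j+1}(\br U)=(j+1)(3+\nu-j)\Delta^jU$ on $\cN$, and the coefficient is nonzero. So $\Delta^jU|_\cN$ is admissible for all $j\ge0$. Suppose that $\pa^l\Delta^jU|_\cN$ is admissible for some $l$ and all $j$. The tensor $U'=\pa^l\Delta^jU$ has degree $\nu'\le-4$, and
\[
(1+\nu')\pa_AU'=D_AU'+\z_A\Delta U'.
\]
Both terms on the right are admissible along $\cN$, and likewise for $\pa^AU'$. The lemma follows by induction on $l$.
\end{proof}

\begin{lem}\label{product}
Every tensor product of $d\ge2$ factors, each a derivative of $Y$ or $\ol Y$ of some order $\ge0$, is strongly admissible.
\end{lem}
\begin{proof}
We also allow derivatives of $\br Y$ and $\br\ol Y$ as factors, and use induction on the number of factors of the original kind. If there are none, the claim is clear. Otherwise, up to conjugation, the product is $\pa^{l'}Y\otimes\Psi$, where $\Psi$ has degree $\le-1$. By the induction hypothesis, $\br Y\otimes\pa^l\Psi$ is strongly admissible for every $l$. Since $Y\otimes\pa^l\Psi$ has degree $\le-4$, it is strongly admissible by Lemma \ref{division}. The identity
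\[
\pa^{l'+1}Y\otimes\pa^l\Psi=\pa(\pa^{l'}Y\otimes\pa^l\Psi)-\pa^{l'}Y\otimes\pa^{l+1}\Psi,
\]
with the indices suitably ordered, then gives the claim for all $l'$.
\end{proof}

\subsection{Proof of completeness}
The following argument adapts the reduction to weak Weyl invariants in \cite{BEG}. The additional point is the bound \eqref{bound}, which keeps the constants in \eqref{divide} away from zero.

\begin{prop}\label{nonlinear}
If $d\ge2$, then $I_d(f)$ is admissible.
\end{prop}
\begin{proof}
By \eqref{leading} and Lemma \ref{Y}, $I_d(f)(e)$ is a form of degree $d$ in the components at $e$ of the tensors $\pa^p\ol\pa{}^qY$ and their conjugates. An index $0$ is a contraction with $\z^A$. By Euler's identity and the derivatives of the relations $\z\lrcorner\,Y=0$, it can be eliminated in favor of tensors of the same list. The same holds for $\ol0$.

Averaging over the elements $\mathrm{diag}(1,e^{ix},1)\in G$, we may assume that each monomial has as many indices $1$ as $\ol1$. We pair these indices, substitute
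\[
U_{1\ol1}=g^{A\ol B}U_{A\ol B}-U_{0\ol\infty}-U_{\infty\ol0}
\]
for each pair, and eliminate $0$ and $\ol0$ again. Then $I_d(f)(e)$ is a sum of terms of the following kind: a partial contraction of $d$ tensors from the list, with $c$ contracted pairs, whose $m$ free unbarred indices are set to $\infty$ and whose $m'$ free barred indices are set to $\ol\infty$.

A factor with $\mu$ unbarred and $\mu'$ barred indices has weight $(-\mu,-\mu')$. So the partial contraction has weight $(-c-m,-c-m')$, and $a_\lambda$ multiplies the term by $\lambda^{-2(c+m+m')}$. Since $a_\lambda$ multiplies $I_d(f)(e)$ by $\lambda^{-2s}$, we may keep only the terms with $c+m+m'=s$. We claim that every nonzero term satisfies
\begin{equation}\label{bound}
c+m\ge2,\qquad c+m'\ge2.
\end{equation}
If a derivative of $Y$ occurs, then $c+m\ge3$. Otherwise all factors are derivatives of $\ol Y$. In each of them, the two skew indices cannot both be $\ol\infty$, so one is contracted with an unbarred index. Hence $c\ge d\ge2$. This proves the first inequality, and the second is its conjugate.

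By \eqref{bound}, we have $m,m'\le s-2$. Multiply each partial contraction by $s-2-m$ factors $\z_A$ and $s-2-m'$ factors $\z_{\ol B}$, and take the sum. We obtain a $G$-equivariant tensor $C$ of weight $(-2,-2)$, with $s-2$ indices of each type, such that
\[
C_{\infty\cdots\infty\,\ol\infty\cdots\ol\infty}(e)=I_d(f)(e).
\]
It is admissible by Lemma \ref{product}. Equivariance under $G_+$ shows that
\[
C(v,\dots,v,\bar v,\dots,\bar v)=|\z_Av^A|^{2(s-2)}I_d(f)\quad\text{at }e
\]
for null vectors $v$ with $v^\infty=1$, and hence for all null vectors. The difference of the two sides is therefore divisible by $g_{A\ol B}v^A\ol{v^B}$. As $G$ is transitive on $\cN$, the trace-free symmetric part of $C$ equals
\[
\z_{A_1}\cdots\z_{A_{s-2}}\,\z_{\ol B_1}\cdots\z_{\ol B_{s-2}}\,I_d(f)
\]
along $\cN$. This tensor is thus admissible.

We remove the factors $\z$ one at a time by \eqref{divide}. At each step the remaining tensor $\Phi$ has weight $(v,v')$ with $v,v'\le-2$. Moreover, $v'\le-3$ if a factor $\z_A$ is being removed, and $v\le-3$ in the other case. So none of the constants vanishes, and $I_d(f)$ is admissible.
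\end{proof}

\begin{prop}\label{linear}
If $d=1$, then $I_1(f)$ is admissible.
\end{prop}
\begin{proof}
Lemma \ref{operators} gives $s=3$. By weight and rotation invariance, every CR invariant of this weight is a multiple of $\sA^0_{44}$, as observed by Graham \cite{G}. An admissible scalar of weight $(-3,-3)$ that is linear in $\psi$ is the leading part of a Weyl invariant; see the proof of Theorem \ref{complete} below. So it suffices to find one that is nonzero.

The function $\Scal$ has weight $(-1,-1)$ and vanishes for $\psi=\br^4a$, since then $M_\e$ is flat. Its first nonzero Taylor coefficient, say that of $\br^j$, is therefore an invariant operator $\cE(1,1)\to\cE(-1-j,-1-j)$. If $j\le2$, then $j=2$ by Lemma \ref{operators}. In that case $\Delta^2\Scal|_\cN\ne0$ by \eqref{comm1}, and we are done.

Suppose instead that $\Scal=O(\br^3)$. The trace of \eqref{EM} gives $\tr N=-2\br\Scal$, and so
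\[
2\br\Ric=-2N-\Scal\cdot K\otimes K.
\]
Thus $\Ric$ is Hermitian modulo $O(\br^2)$.

We can also compute $\Ric$ from \eqref{gamma}. The K\"ahler metrics contribute the Hermitian tensor $-\pa_A\pa_{\ol B}(\br^3\cO)$. The tensor $\g$ contributes
\[
\tfrac12\bigl(-\pa^c\pa_c\g_{ab}+\pa_a\pa^c\g_{bc}+\pa_b\pa^c\g_{ac}-\pa_a\pa_b\tr\g\bigr).
\]
Here $\pa^c\pa_c\g=O(\br^2)$ by \eqref{comm1}, because $b$ has degree $-4$. The properties of $b$ along $\cN$ give $\pa^c\g_{ac}=O(\br^2)$ and $\tr\g=O(\br^3)$. The contribution of $\g$ is therefore $\br\,d\br\cdot\eta'+O(\br^2)$ for some $1$-form $\eta'$.

It follows that $d\br\cdot\eta'$ is Hermitian along $\cN$. As a quadratic form it vanishes on a real hyperplane, which meets every complex line nontrivially. Hence it is zero, and
\[
\Ric_{A\ol B}=-6\br\,\z_A\z_{\ol B}\,\cO+O(\br^2).
\]
By \eqref{comm1}, $\Delta\Ric_{A\ol B}=6\,\z_A\z_{\ol B}\,\cO$ on $\cN$. Applying \eqref{divide} twice, with $(v,v')=(-2,-3)$ and $(-3,-3)$, shows that $\cO|_\cN$ is admissible. It is not identically zero.
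\end{proof}

\begin{proof}[Proof of Theorem \ref{complete}]
Consider an admissible scalar of weight $(-s,-s)$ and of degree $d$ in $\psi$. It is a linear combination of complete contractions, each with $d$ factors $\pa^lR$. Replace $g$, $J$, $E$, $\pa^lR$ by $\wt g$, $\wt\nabla K$, $-\wt\nabla_KK$, $\wt\nabla^l\wt R$ respectively. The result is a Weyl invariant $W$ of weight $(-s,-s)$. Since $\wt\nabla^l\wt R=\e\,\pa^lR+O(\e^2)$ along a deformation, $W(M_\e)$ equals $\e^d$ times the given scalar, modulo $O(\e^{d+1})$.

Now let $I$ be a nonconstant scalar CR invariant whose lowest degree is $d$. By Propositions \ref{nonlinear} and \ref{linear}, there is a Weyl invariant $W$ with $(I-W)(M_\e)=O(\e^{d+1})$ for every deformation. Taking the normal forms with coefficients $\e\sA$, we see that $I-W$ has only terms of degree $>d$. The degree is at most $s/2$, so after finitely many steps $I$ is expressed as a sum of Weyl invariants.
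\end{proof}

\section{CR GJMS operators in all dimensions}

We return to the setting of \S\ref{kahler}. Thus $M\subset\bC^{n+1}$ is a Levi-nondegenerate hypersurface, of any signature, and $\br$ is a Fefferman potential.

\subsection{The critical operator on tensors}
\begin{prop}\label{critical}
Let $U$ be a tensor of weight $(0,0)$ with any number of unbarred upper and lower indices. Then $\Delta^{n+1}U|_\cN$ depends only on $U|_\cN$ and is independent of the choice of $\br$.
\end{prop}
\begin{proof}
By Lemma \ref{extension}, we may choose the extension so that $\Delta U=\br^n\Theta$. Let $\br'=\br+O(\br^{n+3})$ be another potential. Then $g'_{A\ol B}=g_{A\ol B}+\br^{n+1}b_{A\ol B}$ for a smooth tensor $b$. Hence the inverse metrics differ by $O(\br^{n+1})$, and
\[
\Gamma'^C_{AB}-\Gamma^C_{AB}=(n+1)\br^n\z_A\,b_B{}^C+O(\br^{n+1}).
\]
Denote by $b\,\sharp$ the action of the endomorphism $b_B{}^C$ on tensors. From \eqref{laplacian} and $g^{A\ol B}\z_A=\ol{\z^B}$ we obtain
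\[
(\Delta'-\Delta)U=(n+1)\br^n\,b\,\sharp\bigl(\ol{\z^B}\pa_{\ol B}U\bigr)+O(\br^{n+1}).
\]
The first term vanishes because $U$ has weight $(0,0)$. Thus $\Delta'U=\br'^n\Theta+O(\br^{n+1})$. By Lemma \ref{extension}, $\Delta'^{\,n+1}U$ and $\Delta^{n+1}U$ are the same multiple of $\Theta$ on $\cN$.
\end{proof}

\subsection{Translation}
Let $w,w'\in\bN_0$, and put $\ell=w+w'$ and $k=n+1+\ell$. For $f\in\cE(w,w')$, define
\begin{equation}\label{P}
Pf:=D_{B_{w'}}\cdots D_{B_1}D^{A_w}\cdots D^{A_1}\,\Delta^{n+1}\,D_{A_1}\cdots D_{A_w}D^{B_1}\cdots D^{B_{w'}}f.
\end{equation}
The tensor to which $\Delta^{n+1}$ is applied has weight $(0,0)$. By Lemma \ref{D} and Proposition \ref{critical}, $Pf$ is a well-defined density, of weight
\[
(-n-1-w',-n-1-w)=(w-k,w'-k),
\]
and it is independent of $\br$. Consequently $P$ commutes with biholomorphisms.

\begin{lem}\label{flat}
For the flat model, $P$ is a nonzero constant multiple of $\Delta^k$.
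\end{lem}
\begin{proof}
Extend $f$ so that $\Delta f=\br^{k-1}\Theta$. A derivative of $f$ of order $j<\ell$ has degree $\ell-j$, and its Laplacian vanishes on $\cN$. Hence the $\ell$ operators on the right of \eqref{P} produce $\frac{(k-1)!}{n!}\pa^\ell f$ on $\cN$, where $\pa^\ell=\pa_{A_1}\cdots\pa_{A_w}\pa^{B_1}\cdots\pa^{B_{w'}}$. By \eqref{comm1},
\[
\Delta^{n+1}f=c\,\br^\ell\Theta+O(\br^{\ell+1}),\qquad c=\prod_{m=\ell+1}^{k-1}m(m-k)\ne0.
\]
Since $\Delta$ commutes with $\pa^\ell$, we have on $\cN$
\[
\Delta^{n+1}\pa^\ell f=c\,\ell!\;\z_{A_1}\cdots\z_{A_w}\z^{B_1}\cdots\z^{B_{w'}}\Theta.
\]
The remaining operators remove the factors $\z$ according to \eqref{divide}. At each step $v,v'\le-n-1$. Moreover, $v'\le-n-2$ if a factor $\z_A$ is being removed, and $v\le-n-2$ in the other case. So all the constants are nonzero. Thus $Pf$ is a nonzero multiple of $\Theta|_\cN$, and hence of $\Delta^kf|_\cN$ by Lemma \ref{extension}.
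\end{proof}

\subsection{Naturality}
\begin{lem}\label{naturality}
For real analytic $M$ and $\th$, the operator $P$ is given by a universal formula in the Tanaka-Webster connection, curvature and torsion.
\end{lem}
\begin{proof}
Continue the Reeb orbits holomorphically, and identify a neighborhood of $M$ in $\bC^{n+1}$ with a neighborhood in $M\times\mathbb{R}_x$ by $(y,x)\mapsto\exp(ixT)y$. The holomorphic extension of a CR function $F$ is $e^{ixT}F$. Hence $T^{0,1}\bC^{n+1}$ is spanned by $\pa_x-iT$ and the fields $e^{ix\,\mathrm{ad}\,T}Z_{\ol\a}$. Since
\[
[T,Z_{\ol\a}]=\nabla^{\rm TW}_TZ_{\ol\a}-A^\b{}_{\ol\a}Z_\b,
\]
the $(1,0)$-forms are spanned by $\th+i\,dx$ and $\th^\a-\varphi^\a{}_{\ol\b}\,\th^{\ol\b}$, where the Taylor coefficients of $\varphi$ in $x$ are natural tensors.

The wedge product of these forms identifies the canonical bundle of $\bC^{n+1}$ with the pull-back of $K_M$. It therefore identifies a neighborhood of $\cN$ in $\bC^{n+2}$ with a neighborhood in $\cN\times\mathbb{R}_x$. On this product we use the frame consisting of $E$, $K$, $\pa_x$ and the Tanaka-Webster horizontal lifts of $T,Z_\a,Z_{\ol\a}$. We call a tensor {\it universal} if its Taylor coefficients in this frame are powers of $t$ times natural tensors.

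The tautological $(n+1,0)$-form is universal, apart from the phase given by the fiber coordinate. Its exterior derivative is a constant multiple of $d\z^0\wedge\cdots\wedge d\z^{n+1}$, and it determines the complex structure. By the Tanaka-Webster structure equations, the complex structure and the real volume form of $\bC^{n+2}$ are then universal.

The defining function $t^2x$ has constant nonzero Monge-Amp\`ere determinant along $\cN$. Starting from a constant multiple of it, each step of Fefferman's recursion multiplies the function by a polynomial in its determinant. We thus obtain a universal potential, whose metric, inverse metric and connection are universal as well. Extend $f$ independently of $x$ and evaluate \eqref{P} with this potential. The result is polynomial in the Tanaka-Webster derivatives of the curvature and torsion, and linear in those of $f$. It does not depend on the unitary frame, so by Weyl's theorem it is a linear combination of complete contractions.
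\end{proof}

\begin{proof}[Proof of Theorem \ref{GJMS}]
For $(w,w')\notin\bN_0\times\bN_0$, the statement is \cite[Theorem 1.2]{GG}. For $w,w'\in\bN_0$, the formula of Lemma \ref{naturality} defines a natural operator $P$ on all smooth Levi-nondegenerate CR manifolds. It is independent of $\th$ for real analytic data, because \eqref{P} does not involve $\th$. Since this independence is an identity between finite jets, it holds in general.

By homogeneity under constant rescalings of $\th$, each term of $P$ that contains curvature or torsion has order at most $2k-2$. The principal part of $P$ is therefore that of the flat model. By Lemma \ref{flat}, a constant multiple of $P$ has the principal part of $\Delta_b^k$.
\end{proof}

\end{document}
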